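\documentclass[letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\tf}{\tilde f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\spars}{sp}

\title{Polymatroidal Flows and Submodular Hypergraph Partitioning\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum flows can be computed in almost-linear time. No such bound has been known, even approximately, for the polymatroidal flows of Lawler and Martel, in which the arcs at a node share a submodular capacity. These flows are also the bottleneck in the hypergraph partitioning framework of Chen, Orecchia and Tani.

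Our first contribution is a randomized algorithm for $(1+\eps)$-approximate maximum flow in a \emph{directed} graph under an \emph{arbitrary} collection of weighted polymatroid constraints on its arcs. It uses $N^{1+o(1)}\eps^{-O(1)}$ time and value-oracle queries, where $N$ is the size of the graph plus the total size of the constraints. There is no further dependence on the size of any single constraint. The problem contains polymatroidal maximum flow and its multicommodity version, weighted polymatroid intersection, and maximum flow with linear packing side constraints.

Our second contribution is a consequence of the first: an almost-linear time $O(\log n)$-approximation for minimum ratio-cut on hypergraphs with any polymatroidal cut functions, directed or undirected. This running time was previously available only for cut functions that reduce to ordinary flow networks, or that have small rank.
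\end{abstract}

\section{Introduction}

Many flow problems have capacities that are shared among arcs. A transmitter divides its bandwidth among outgoing links, several commodities compete for one road, and a hyperedge limits the total flow through its vertices. Polymatroids are the classical model for such sharing.

\begin{definition}[Polymatroid]
A \emph{polymatroid function} on a finite set $E$ is a non-decreasing submodular function $F:2^E\to\R_{\ge0}$ with $F(\varnothing)=0$. Its \emph{polymatroid} is
\[
\cP(F)=\{x\in\R^E_{\ge0}: x(X)\le F(X)\text{ for all }X\subseteq E\}.
\]
\end{definition}

Lawler and Martel~\cite{LM82} and Hassin~\cite{Has82} studied networks in which the flow entering each node, and the flow leaving it, must each lie in a polymatroid. These \emph{polymatroidal networks} keep the max-flow min-cut theorem, and they generalize both network flow and matroid intersection. We work in a broader model, where constraints may overlap, may involve arcs that are far apart, and may carry coefficients.

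\begin{definition}[Polymatroidal Constraint]\label{def:constraint}
A \emph{polymatroidal constraint} on a digraph $D=(V,E)$ consists of a set $E_i\subseteq E$, positive coefficients $(a_{i,e})_{e\in E_i}$ and a polymatroid function $F_i$ on $E_i$. A vector $f\in\R^E_{\ge0}$ satisfies it \emph{with congestion $c$} if $(a_{i,e}f_e)_{e\in E_i}\in c\,\cP(F_i)$, and \emph{satisfies} it if this holds for $c=1$. The \emph{size} of a digraph with constraints is $N=|V|+|E|+\sum_i|E_i|$.
\end{definition}

\noindent
If $F_i$ is constant on non-empty sets, the constraint is a linear packing inequality. Arc capacities, vertex capacities and cost budgets are therefore special cases. Throughout, we assume that all $a_{i,e}$ and $F_i(\{e\})$ lie between $N^{-O(1)}$ and $N^{O(1)}$, and that each $F_i$ is given by a value oracle.

Our motivation is the work of Chen, Orecchia and Tani~\cite{COT23} on hypergraph partitioning. They identify \emph{polymatroidal cut functions} as a broad class that admits polylogarithmic approximations. They then reduce $O(\log n)$-approximate partitioning to polylogarithmically many approximate polymatroidal flow problems. For the standard and directed hypergraph cut functions, these are ordinary flow problems, and the algorithm runs in almost-linear time. For the general class it takes time $\tilde O(n\sum_h\Theta_h)$, where $\Theta_h$ is the cost of quadratic optimization over the base polytope of hyperedge $h$. This is at least quadratic in $n$. We remove this gap.

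\paragraph{Previous Work on Polymatroidal Flows}
Exact polymatroidal flows can be found in polynomial time by augmenting paths~\cite{LM82,TTT86}, or by decomposable submodular minimization~\cite{ENV17}. Chekuri et al.~\cite{CKRV12} developed the multicommodity theory. Axiotis et al.~\cite{AKMSV21} reduce decomposable minimization to ordinary maximum flows, with an overhead polynomial in the size $r$ of the largest summand. Dong et al.~\cite{DJLPY22} use nearly linearly many subgradient calls, each costing up to $r$ evaluations. For a single submodular function on $n$ elements, Ene and Nguyen~\cite{EN26} recently obtained $\tilde O(n^2)$ evaluations and $\tilde O(n^3)$ time. These algorithms are exact, but all of them are at least quadratic when $r$ is unrestricted.

Nearly linear bounds are known for approximate problems without a network, including matroid intersection~\cite{CLSSW19,BT25}, submodular minimization with additive error~\cite{ALS20}, and packing linear programs~\cite{KY14}.

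\paragraph{Previous Work on Almost-Linear Time Flow Algorithms}
Chen et al.~\cite{CKLPPS22} minimize arc-separable convex costs over flows in almost-linear time. A deterministic data structure for their central subproblem, the minimum-ratio cycle problem, was given in~\cite{CKLMP24}. Some non-separable problems have been reduced to these algorithms, such as hypergraph Laplacian systems~\cite{Yos26} and approximate multicommodity flow~\cite{CGS25,Kol26}. For general packing side constraints, the standard method~\cite{GK07} performs about $N$ shortest-path computations. We are not aware of an earlier almost-linear time algorithm for Definition~\ref{def:constraint}, even when all constraints are linear.

\paragraph{Our Contributions}
\begin{itemize}
\item We compute $(1+\eps)$-approximate maximum flows in digraphs, with dual certificates, under arbitrary polymatroidal constraints. The cost is $N^{1+o(1)}\eps^{-O(1)}$ time and evaluations.
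\item Within the same bound, we meet arbitrary integer demands and arc capacities exactly, and only the polymatroidal constraints are relaxed.
\item We obtain an almost-linear time $O(\log n)$-approximation for minimum ratio-cut, for the whole class of polymatroidal cut functions.
\end{itemize}
Our algorithm is not exact. Replacing $\eps^{-O(1)}$ by $\log^{O(1)}(1/\eps)$ would, through polymatroid intersection, minimize polynomially bounded integer submodular functions with almost linearly many evaluations. We do not achieve this, and we have not optimized the exponent of $\eps$.

\paragraph{Paper Organization}
Section~\ref{sec:results} states our results and outlines the method. Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:core} gives the main algorithm and its analysis. Section~\ref{sec:flows} derives the results on flows and cuts, and Section~\ref{sec:partition} treats hypergraph partitioning. Two routine proofs are in Appendix~\ref{sec:omitted}.

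\section{Our Results}\label{sec:results}

\subsection{Flows under Polymatroidal Constraints}

The dual objects for our problem are \emph{prices} $y=(y_i)_i$ with $y_i\in\R_{\ge0}^{E_i}$. They have a volume and induce arc lengths:
\[
\vol(y)=\sum_i\bar F_i(y_i),\qquad \len_y(e)=\sum_{i:\,e\in E_i}a_{i,e}\,y_{i,e}.
\]
Here $\bar F_i(y_i)=\max_{u\in\cP(F_i)}\ip{y_i}{u}$ is the Lov\'asz extension. Every $f$ that satisfies the constraints has $\ip{\len_y}{f}\le\vol(y)$. So if every $s$-$t$ path has length at least $1$, no feasible $s$-$t$ flow has value above $\vol(y)$.

\begin{theorem}\label{thm:maxflow}
Consider a digraph with polymatroidal constraints of size $N$, in which every arc lies in some constraint and $t$ is reachable from $s$. Let $\eps\in(0,1]$. A randomized algorithm using $N^{1+o(1)}\eps^{-O(1)}$ time and evaluations returns, with high probability, both:
\begin{enumerate}
\item an $s$-$t$ flow of some value $v$ that satisfies every constraint;
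\item prices $y$ with $\vol(y)\le(1+\eps)v$ under which every $s$-$t$ path has length at least $1$.
\end{enumerate}
\end{theorem}

The approximation can be confined to the polymatroidal constraints.

\begin{theorem}\label{thm:demands}
Consider a digraph with polymatroidal constraints of size $N$, together with polynomially bounded integer demands $b$ and integer capacities on any subset of the arcs. Within the bounds of Theorem~\ref{thm:maxflow}, and with high probability, one can do one of the following:
\begin{enumerate}
\item find a flow that routes $b$ exactly, obeys the arc capacities exactly, and satisfies the polymatroidal constraints with congestion $1+\eps$;
\item correctly report that no such flow has congestion $1$.
\end{enumerate}
\end{theorem}

Several classical problems are special cases.

\begin{corollary}\label{cor:cases}
For polynomially bounded data, the following can be $(1+\eps)$-approximated with high probability in $N^{1+o(1)}\eps^{-O(1)}$ time and evaluations:
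\begin{enumerate}
\item maximum flow and minimum cut in a directed polymatroidal network with $m$ arcs, where $N=m$;
\item maximum concurrent flow of $k$ commodities in such a network, where $N=km$;
\item a maximum-weight point in the intersection of $k$ polymatroids on $n$ elements, where $N=kn$.
\end{enumerate}
\end{corollary}

\subsection{Submodular Hypergraph Partitioning}

Let $G$ be a hypergraph on $n$ vertices with hyperedge weights $w$ and vertex weights $\mu$, and let $\spars(G)=n+\sum_h|h|$. In the model of~\cite{COT23}, each hyperedge $h$ has two polymatroid functions $F_h^-,F_h^+$ on its vertices. The cut function and the ratio-cut objective are
\[
\delta_G(S)=\sum_h w_h\min\{F_h^-(h\cap S),\,F_h^+(h\setminus S)\},\qquad
\Psi_G(S)=\frac{\delta_G(S)}{\min\{\mu(S),\mu(\bar S)\}}.
\]
We assume that the weights are polynomially bounded integers, and that all non-zero values of $F_h^\pm$ lie between $\spars(G)^{-O(1)}$ and $\spars(G)^{O(1)}$.

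\begin{theorem}\label{thm:partition}
There is a randomized $O(\log n)$-approximation algorithm for $\min_S\Psi_G(S)$ that uses $\spars(G)^{1+o(1)}$ time and evaluations of the functions $F_h^\pm$.
\end{theorem}

\subsection{Supplying Capacity Instead of Enforcing It}

A polymatroid has exponentially many inequalities, and a single path can affect many of them. Our algorithm never tracks these inequalities. It keeps one number $U_e$ per arc, the capacity \emph{supplied} to $e$ so far. The vector $U$ only grows, and it stays close to a non-negative combination of points of the polymatroid. If $x_e$ is the load of $e$ and $\sigma$ is a scale parameter, we measure the fit between flow and supply by
\[
\sum_e x_e\rho_e^{\,p},\qquad \rho_e=\sigma x_e/U_e,\qquad p\approx\eps^{-1}\log N .
\]
This function is arc-separable, and two operations decrease it.

The first pushes flow around a cycle. Once no cycle helps, the numbers $\rho_e^{\,p}$ are prices under which the current flow has almost minimum cost. The dual solution is thus an explicit function of the primal one, so we never need shortest paths while the algorithm runs.

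The second supplies more capacity, in the direction of the greedy vector for those prices. If this direction makes slow progress, the prices have small volume and certify infeasibility. The greedy vector can be dense and can change at every step. We therefore sample just one of its coordinates, with probabilities chosen so that one $U_e$ grows by a fixed factor. Since $U_e$ has polynomial range, there are only $\tilde O(N/\eps^2)$ such steps.

Both operations decrease the same potential, so neither can undo the progress of the other. This is why the flow can be kept near-optimal through all the supply steps in almost-linear total time.

Several ingredients come from earlier work. The cycle steps and the barrier follow the $\ell_1$ interior point method of~\cite{CKLPPS22}, and we use the data structure of~\cite{CKLMP24} as a black box. Replacing a dense update by a sampled one appears in~\cite{KY14}, and for flows in~\cite{BPS21}. Sampling from greedy vectors by binary search is in the spirit of~\cite{CLSW17,ALS20}. The rounding of prices to cuts is that of~\cite{CKRV12}. What we add is the supply process and its joint analysis with the interior point method.

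\section{Preliminaries}\label{sec:prelim}

\paragraph{Flows}
A \emph{flow with demand $b$} is a vector $f\in\R^E_{\ge0}$ whose outflow minus inflow at each node $v$ is $b_v$. A \emph{circulation} is a vector $\Delta\in\R^E$, of any signs, with zero demand. We write $a\circ f$ for the entrywise product.

\paragraph{Polymatroids}
For an ordering $e_1,e_2,\dots$ of a subset of $E$, the \emph{greedy vector} has
\[
u_{e_j}=F(\{e_1,\dots,e_j\})-F(\{e_1,\dots,e_{j-1}\}),
\]
and is zero outside the subset. We use Edmonds' theorem~\cite{Edm70}: $u\in\cP(F)$, and if the ordering lists the support of $y\ge0$ by non-increasing value, then
\[
\ip yu=\bar F(y)=\int_0^\infty F(\{e:y_e\ge r\})\,dr .
\]
The set $\cP(F)$ is convex and closed under decreasing coordinates within $\R^E_{\ge 0}$. For functions on disjoint ground sets, the direct sum is $F(X)=\sum_iF_i(X\cap E_i)$.

\paragraph{Model of Computation}
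Arithmetic on real numbers has unit cost. An \emph{evaluation} computes one value of one function $F_i$. Apart from the final rounding to a cut, every set we evaluate is a prefix of a list kept in a balanced search tree, and it is passed to the oracle by a pointer. In the rounding, it is an interval of a sorted list. Our time bounds exclude the time spent inside the oracle, including any time it needs to read its argument.

\paragraph{Minimum-Ratio Cycles}
We use the min-ratio cycle solver of Chen, Kyng, Liu, Meierhans and Probst Gutenberg in the following form.

\begin{theorem}[\cite{CKLMP24}]\label{thm:cycles}
There are $\kappa=m^{-o(1)}\le1$ and a deterministic data structure with the following behavior. It receives a digraph with $m$ arcs, a vector $f\in\R^E$, parameters $q,\xi>0$, lengths $\ell_e>0$, and gradients $g_e$ with $|g_e|\le\ell_e$. The logarithms of $q$, $\xi$ and all lengths must have absolute value $\log^{O(1)}m$. It maintains $f$ implicitly under two operations.
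\begin{itemize}
\item \textsc{Update} changes $\ell_e$ and $g_e$ for one arc.
\item \textsc{Step} either certifies that $\ip g\Delta\ge-q\|\ell\circ\Delta\|_1$ for all circulations $\Delta$, or adds to $f$ a circulation $\Delta$ with
\[
\|\ell\circ\Delta\|_1\le\xi\qquad\text{and}\qquad\ip g\Delta\le-\kappa q\xi .
\]
It then reports some arcs together with their current values $f_e$. These include every arc for which the sum of $\ell_e|\Delta_e|$, over the steps since it was last reported, has reached $\xi$.
\end{itemize}
Any $T$ adaptively chosen operations take $(m+T)m^{o(1)}$ time in total, including all reports and the final output of $f$.
\end{theorem}

\section{An Almost-Linear Time Algorithm via Sampled Capacity}\label{sec:core}

In this section every arc lies in exactly one constraint. We write $F$ for the direct sum of the $F_i$ and $a_e$ for the coefficient of arc $e$. All our results follow from the next statement.

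\begin{proposition}\label{prop:core}
Let $D$ have $m$ arcs, let $\eps\le1/100$, and put $\gamma=\exp(\eps)$. Suppose we are given a flow $f^0$ with demand $b$ and a number $W=m^{O(1)}$ with $W\ge\max\{m,1/\eps\}$, such that all $a_e$, $F(\{e\})$ and $f^0_e$ lie in $[1/W,W]$. Using $m^{1+o(1)}\eps^{-O(1)}$ time and evaluations, we can find with high probability either
\begin{enumerate}
\item a flow $f$ with demand $b$ such that $a\circ f\in\gamma^{30}\,\cP(F)$, or
\item a vector $y\ge0$ such that $\ip{a\circ y}{f'}>\bar F(y)$ for every flow $f'$ with demand $b$.
\end{enumerate}
\end{proposition}

\subsection{The Potential and the Algorithm}

Let $L=\ln W$, let $C\ge1$ be a large constant that controls the failure probability, and set
\begin{gather*}
p=\lceil L/\eps\rceil,\qquad M=W^4,\qquad \alpha=\frac1{30L},\qquad \nu=\frac{\eps M}{2m},\\
\eta=\frac{\eps}{Cp},\qquad \zeta=\frac{\kappa\eps}{4p},\qquad \xi=\frac{\zeta\nu\alpha}4 .
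\end{gather*}
Since $W\ge100$, we have $1/p\le\eps$, $\ p+1\le W^2$, $\ \nu\alpha\ge1$, and $F(E)\le mW\le\eps M$.

The algorithm keeps a supply vector $U$, a scale $\sigma$, and a counter $\tau$ for the amount of polymatroid spent. For $f\in\R^E_{>0}$ define
\[
\rho_e(f)=\frac{\sigma a_ef_e}{U_e},\qquad
\Phi(f)=\sum_ea_ef_e\,\rho_e(f)^p+\nu\sum_ef_e^{-\alpha}.
\]
The flow $f$ is held by the data structure of Theorem~\ref{thm:cycles}, run with $q=\eps$ and the above $\xi$. Let $\tf_e$ be the most recently reported value of $f_e$. From $\tf$, $U$ and $\sigma$ we derive
\[
y_e=\rho_e(\tf)^p,\qquad \beta_e=\nu\alpha\tf_e^{-1-\alpha},\qquad
g_e=(p+1)a_ey_e-\beta_e,\qquad \ell_e=(p+1)a_ey_e+\beta_e .
\]
Thus $g=\nabla\Phi(\tf)$. Whenever $g_e$ or $\ell_e$ changes, we call \textsc{Update}.

We also round the prices. If $y_e\ge1$, let $\lambda_e$ be the largest integer power of $\gamma$ that is at most $y_e$. Otherwise let $\lambda_e=0$. Then
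\begin{equation}\label{eq:round}
\lambda_e\le y_e\le\gamma\lambda_e+1 .
\end{equation}
Order the arcs with $\lambda_e>0$ by non-increasing $\lambda_e$, breaking ties first by $U_e$ and then by index. Let $u$ be the greedy vector of this ordering, so that $u\in\cP(F)$ and $\ip\lambda u=\bar F(\lambda)$. The algorithm does not compute $u$ explicitly.

\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm 1} \textsc{SupplyAndRoute}.

\smallskip
\textbf{Initialize:} $f=\tf=f^0$, \ $U_e=W^{-3}$ for all $e$, \ $\sigma=W^{-5}$, \ $\tau=0$.

\smallskip
\textbf{Repeat:} perform the first of the following that applies.
\begin{enumerate}
\item \emph{Scaling step.} If $\Phi(\tf)<M$: return $(f,\tau)$ if $\sigma\ge1$, and otherwise multiply $\sigma$ by $\gamma^{1/p}$.
\item \emph{Flow step.} Call \textsc{Step}. If it adds a circulation, set $\tf_e=f_e$ for each reported arc.
\item \emph{Certificate.} If $\bar F(\lambda)<(1-8\eps)M$, return $y$.
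\item \emph{Supply step.} Let $\omega=\eta\big/\sum_e(u_e/U_e)$. Choose one arc $e$ with probability $\omega u_e/(\eta U_e)$. Multiply $U_e$ by $1+\eta$ and add $\omega$ to $\tau$.
\end{enumerate}
}}
\end{center}

\noindent
In a supply step $\bar F(\lambda)>0$, so $u\ne0$ and the probabilities sum to $1$. The expected increase of $U$ in that step is exactly $\omega u$.

\subsection{Maintaining the Invariants}

\begin{lemma}\label{lem:invariants}
The following hold throughout a run, for every arc $e$:
\begin{enumerate}
\item[(i)] $|f_e-\tf_e|\le\zeta\tf_e$;
\item[(ii)] $\Phi(f)\le\gamma^2M$;
\item[(iii)] $W^{-3}\le U_e\le5M$, \ $W^{-5}\le\sigma\le2$, \ and $0<f_e\le W^{11}$.
\end{enumerate}
Moreover, each flow step decreases $\Phi(f)$ by at least $\kappa\eps\xi/2$.
\end{lemma}

\noindent
We first note a consequence of (i). Each term of $\Phi$ is a multiple of a power of $f_e$, with exponent at most $p+1$ in absolute value. Since $2(p+1)\zeta\le\eps$, the ratio between its values at $f$ and at $\tf$ lies in $[\gamma^{-1},\gamma]$. The same holds for $\rho_e^{\,p+1}$. With (ii), this gives $\Phi(\tf)\le\gamma^3M\le2M$.

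\begin{proof}
We argue by induction on the steps. Initially $\rho_e\le1$, so $\Phi(f)\le mW^2+\nu mW^\alpha\le2\eps M$, and all the claims hold.

Consider a flow step. The number $\tf_e$ is an earlier value of $f_e$, so $\tf_e^{\,\alpha}\le W^{11\alpha}\le2$. Since $e$ was last reported, its length has been at least $\beta_e\ge\nu\alpha/(2\tf_e)$. The sum of $\ell_e|\Delta_e|$ since then, including the present step, is at most $2\xi$. Hence every point $f'$ on the segment from $f$ to $f+\Delta$ satisfies
\[
|f'_e-\tf_e|\le2\xi/\beta_e\le\zeta\tf_e .
\]
This proves (i) and positivity. The two terms of $\partial\Phi/\partial f_e$ are multiples of $f_e^{\,p}$ and $f_e^{-1-\alpha}$. Therefore
\[
|\nabla\Phi(f')_e-g_e|\le2p\zeta\,\ell_e=\tfrac12\kappa\eps\,\ell_e .
\]
Integrating along the segment,
\[
\Phi(f+\Delta)-\Phi(f)\le\ip g\Delta+\tfrac12\kappa\eps\|\ell\circ\Delta\|_1\le-\tfrac12\kappa\eps\xi .
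\]

A supply step does not increase $\Phi(f)$. A scaling step begins with $\Phi(f)\le\gamma\Phi(\tf)<\gamma M$ and multiplies $\Phi(f)$ by at most $\gamma$. This proves (ii).

The scale is raised only when $\sigma<1$, so $\sigma\le2$. An arc chosen in a supply step has $\lambda_e>0$, and hence $\rho_e(\tf)\ge1$. Just before the increase we then have $U_e\le\sigma a_e\tf_e\le\sigma\Phi(\tf)\le4M$, so afterwards $U_e\le5M$. Finally, if $\rho_e(f)\ge1$ then $a_ef_e\le\Phi(f)\le2M$. Otherwise $a_ef_e<U_e/\sigma\le5W^9$. In both cases $f_e\le W^{11}$.
\end{proof}

The prices are also polynomially bounded. Indeed,
\[
\rho_e(\tf)^{p+1}=\frac{\sigma}{U_e}\cdot a_e\tf_e\,\rho_e(\tf)^p\le2W^3\cdot2M,
\]
and so
\begin{equation}\label{eq:prices}
y_e\le\max\{1,\rho_e(\tf)^{p+1}\}\le W^8 .
\end{equation}
Next, $\tf_e^{-\alpha}\le2M/\nu\le W^3$ gives $\tf_e\ge W^{-90L}$. All lengths therefore lie between $W^{-12}$ and $\exp(O(L^2))$, as Theorem~\ref{thm:cycles} requires.

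\begin{lemma}\label{lem:count}
Every run has $O(Lp/\eps)$ scaling steps, $O(mL/\eta)$ supply steps and $m^{1+o(1)}\eps^{-5}$ flow steps.
\end{lemma}
\begin{proof}
The first two bounds follow from the ranges of $\sigma$ and $U_e$ in Lemma~\ref{lem:invariants}. Only scaling steps increase $\Phi(f)$, each by $O(\eps M)$. Since $\Phi\ge0$, the total decrease of $\Phi(f)$ is $O(LpM)$. Dividing by $\kappa\eps\xi/2$ gives $O(mL^2p^2\kappa^{-2}\eps^{-3})$ flow steps.
\end{proof}

\subsection{Ensuring Valid Certificates}

When no flow step is available, every flow is expensive under the current prices.

\begin{lemma}\label{lem:stationary}
Suppose $\Phi(\tf)\ge M$ and \textsc{Step} adds no circulation. Then $\ip{a\circ y}{f'}\ge(1-5\eps)M$ for every flow $f'$ with demand $b$.
\end{lemma}
\begin{proof}
Write $z=a\circ y$. Apply the guarantee of \textsc{Step} to the circulation $f'-f$, and use $|f'-f|\le f'+f$. This gives $\ip{g+\eps\ell}{f'}\ge\ip{g-\eps\ell}{f}$, that is,
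\begin{equation}\label{eq:stationary}
(1+\eps)(p+1)\ip z{f'}-(1-\eps)\ip\beta{f'}\ \ge\ (1-\eps)(p+1)\ip zf-(1+\eps)\ip\beta f .
\end{equation}
Also $\ip\beta f\le2\ip\beta\tf\le2\alpha\Phi(\tf)\le M$.

We first take $f'=f^0$ to show that the barrier term is small. By~\eqref{eq:prices}, $\ip z{f^0}\le W^{11}$. So~\eqref{eq:stationary} gives
\[
(1-\eps)\ip\beta{f^0}\le2W^{13}+2M .
\]
Since $f^0_e\ge1/W$, every $\beta_e$ is at most $W^{15}$. As $\nu\alpha\ge1$, we get $\tf_e^{-1-\alpha}\le W^{15}$, and thus $\tf_e^{-\alpha}\le W^{15\alpha}\le2$. The barrier term of $\Phi(\tf)$ is therefore at most $2\nu m=\eps M$. Its other term is $\ip z\tf$, so
\[
\ip zf\ge(1-\eps)\ip z\tf\ge(1-\eps)^2M .
\]

Now let $f'$ be arbitrary. Dropping the non-positive term on the left of~\eqref{eq:stationary},
\[
\ip z{f'}\ge\frac{1-\eps}{1+\eps}\ip zf-\frac{\ip\beta f}{p+1}\ge(1-4\eps)M-\eps M.\qedhere
\]
\end{proof}

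\begin{corollary}\label{cor:certificate}
If a run returns $y$, then $\ip{a\circ y}{f'}>\bar F(y)$ for every flow $f'$ with demand $b$.
\end{corollary}
\begin{proof}
By~\eqref{eq:round},
\[
\bar F(y)\le\gamma\bar F(\lambda)+F(E)<(1+2\eps)(1-8\eps)M+\eps M\le(1-5\eps)M .
\]
Lemma~\ref{lem:stationary} completes the proof.
\end{proof}

\subsection{Ensuring Small Supply}

The next lemma is the heart of the analysis. It says that raising the scale to $1$ consumes, in expectation, little more than one copy of the polymatroid.

\begin{lemma}\label{lem:time}
The final value of $\tau$ in a run satisfies $\Ex[\tau]\le\gamma^{17}$.
\end{lemma}
\begin{proof}
We track $Q=\sigma\Phi(f)\ge0$. Initially $Q\le M\le\eps pM$. Flow steps decrease $Q$.

A scaling step from $\sigma$ to $\sigma'=\gamma^{1/p}\sigma$ multiplies $Q$ by at most $\gamma^{1+1/p}$, and it begins with $\Phi(f)<\gamma M$. We have $\gamma^{1+1/p}-1\le\eps\gamma^3$ and $\sigma'-\sigma\ge\eps\sigma/p$. So $Q$ increases by at most
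\[
\eps\gamma^4\sigma M\le\gamma^4pM(\sigma'-\sigma).
\]
The scale never exceeds $\gamma$, so all scaling steps together increase $Q$ by at most $\gamma^5pM$.

Now condition on the state before a supply step. If arc $e$ is chosen, the term $a_ef_e\rho_e(f)^p$ loses the fraction
\[
1-(1+\eta)^{-p}\ge\frac{p\eta}{1+p\eta}\ge\gamma^{-1}p\eta
\]
of its value. The expected decrease of $Q$ is therefore at least
\[
\sigma\sum_e\frac{\omega u_e}{\eta U_e}\cdot\gamma^{-1}p\eta\cdot a_ef_e\,\rho_e(f)^p
=\gamma^{-1}p\,\omega\sum_eu_e\,\rho_e(f)^{p+1}.
\]
If $u_e>0$ then $\rho_e(\tf)\ge1$, and so $\rho_e(f)^{p+1}\ge\gamma^{-1}\rho_e(\tf)^{p+1}\ge\gamma^{-1}\lambda_e$. No certificate was returned, so $\ip\lambda u\ge(1-8\eps)M\ge\gamma^{-9}M$. Hence $Q$ decreases in expectation by at least $\gamma^{-11}pM\omega$, while $\tau$ increases by $\omega$.

The number of steps is bounded, by Lemma~\ref{lem:count}. Summing over the steps and taking expectations,
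\[
\gamma^{-11}pM\,\Ex[\tau]\le\eps pM+\gamma^5pM\le\gamma^6pM.\qedhere
\]
\end{proof}

The expected increments of $U$ add up to $\sum\omega u\in\tau\cP(F)$. Each actual increment is only an $\eta$ fraction of the current value, so $U$ cannot get far ahead of this sum. We prove the following in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:concentration}
With probability at least $1-O(CW^{5-C/4})$, a run ends with $U\in(\gamma^2\tau+2\eps)\,\cP(F)$.
\end{lemma}

\subsection{Implementing the Supply Steps}

\begin{lemma}\label{lem:implement}
A run uses $m^{1+o(1)}\eps^{-O(1)}$ time and evaluations.
\end{lemma}
\begin{proof}
The data of an arc change when it is reported, when it receives supply, or when $\sigma$ changes. By Lemma~\ref{lem:count} and Theorem~\ref{thm:cycles}, there are $m^{1+o(1)}\eps^{-O(1)}$ such changes, and the data structure runs within the claimed time. The sum $\Phi(\tf)$ is maintained term by term. It remains to compute $\bar F(\lambda)$ and $\omega$, and to sample an arc.

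Since $F$ is a direct sum, the restriction of $u$ to $E_i$ is the greedy vector of $F_i$ for the induced ordering. We keep this ordering in a balanced search tree, one for each $i$. A \emph{block} is a maximal set of arcs of $E_i$ in this ordering with equal $\lambda_e$ and equal $U_e$. Blocks are intervals. By~\eqref{eq:prices} and Lemma~\ref{lem:invariants}, each $E_i$ has at most $J=O(L/\eps)\cdot O(L/\eta)$ blocks.

After each change to an arc of $E_i$, we evaluate $F_i$ on the prefix ending at each of its blocks. This takes at most $J$ evaluations and $O(J\log m)$ time. Consecutive differences give the total of $u$ on each block, and hence the sums
\[
\sum_{e\in E_i}\lambda_eu_e\qquad\text{and}\qquad\sum_{e\in E_i}u_e/U_e .
\]
We store both in a balanced tree indexed by $i$, whose root yields $\bar F(\lambda)$ and $\omega$.

To sample an arc with probability proportional to $u_e/U_e$, first sample $i$ and then a block, each in proportion to its total of $u_e/U_e$. Inside the block $U_e$ is constant. Choose $r$ uniformly between the values of $F_i$ on the prefixes ending just before the block and at its last arc. Return the first arc whose prefix has value at least $r$. This is arc $e$ with probability proportional to $u_e$. Since $F_i$ is non-decreasing, binary search finds it with $O(\log m)$ evaluations.
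\end{proof}

\subsection{Completing the Analysis: Proof of Proposition~\ref{prop:core}}

Perform $\lceil CL/\eps\rceil$ independent runs. If any of them returns prices, output those prices. They are valid by Corollary~\ref{cor:certificate}. Otherwise output the flow of the run with the smallest $\tau$.

By Lemma~\ref{lem:time} and Markov's inequality, a run has $\tau>\gamma^{18}$ with probability at most $\gamma^{-1}$. So the smallest $\tau$ is at most $\gamma^{18}$, except with probability $W^{-C}$. With high probability Lemma~\ref{lem:concentration} holds for all runs, and then the chosen run has
\[
U\in(\gamma^{20}+2\eps)\,\cP(F)\subseteq\gamma^{22}\,\cP(F).
\]
Its flow has demand $b$, since only circulations were added. It ends with $\sigma\ge1$ and $\Phi(f)\le2M$.

Fix an arc $e$. If $a_ef_e\le W^{-3}$, then $a_ef_e\le U_e$. Otherwise $\rho_e(f)^p\le2MW^3\le W^8$, so $\rho_e(f)\le\exp(8L/p)\le\gamma^8$, and $a_ef_e\le\gamma^8U_e$. Hence $a\circ f\le\gamma^8U$, and $a\circ f\in\gamma^{30}\cP(F)$. The running time follows from Lemma~\ref{lem:implement}.\qed

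\section{From Feasibility to Maximum Flows and Minimum Cuts}\label{sec:flows}

\subsection{Proofs of Theorems~\ref{thm:maxflow} and~\ref{thm:demands}}

Proposition~\ref{prop:core} needs a strictly positive starting flow. The next lemma, proved in Appendix~\ref{sec:omitted}, provides one.

\begin{lemma}\label{lem:start}
Suppose a digraph with $m$ arcs is given with an integral flow of demand $b$ whose entries are at most $Z$. In linear time we can delete some arcs that are unused by every flow with demand $b$, and find a flow $f^0$ with demand $b$ and $1/(6m)\le f^0_e\le Z+1$ on the remaining arcs.
\end{lemma}

Given an instance in which every arc lies in some constraint, and an integral flow with polynomially bounded entries, we prepare it in three steps.
\begin{enumerate}
\item Replace each arc by a path with one arc for each constraint that contains it. Flows correspond to flows, and lengths add up along each path. The sets $E_i$ now partition the arcs.
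\item Apply Lemma~\ref{lem:start}. Deleted arcs receive price zero.
\item Add a disjoint directed cycle with $\max\{N,\lceil1/\eps\rceil\}$ arcs, each with a unit capacity constraint and unit starting flow. This ensures that a valid $W=m^{O(1)}$ exists.
\end{enumerate}
The cycle can be removed from either output. For a certificate, this is because flows may vanish on the cycle, and removing its prices only lowers the volume. Below we run Proposition~\ref{prop:core} with accuracy $\eps'=\eps/100$ and $\gamma=\exp(\eps')$. Note that $\gamma^{31}\le1+\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:maxflow}]
Let $b$ be the unit $s$-$t$ demand, and use any $s$-$t$ path as the integral flow. The optimum value $v^*$ lies between $N^{-O(1)}$ and $N^{O(1)}$. To test a value $v$ in this range, multiply all coefficients by $v$ and apply Proposition~\ref{prop:core}.

In its first case, $\gamma^{-30}vf$ is a feasible flow of value $\gamma^{-30}v$. In its second case, let $d$ be the $s$-$t$ distance under $\len_y$ with the original coefficients. Then $vd>\vol(y)$. So the prices $y/d$ give every $s$-$t$ path length at least $1$ and have volume less than $v$.

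The second case cannot occur when $v\le v^*$, and the first cannot occur when $v>\gamma^{30}v^*$. Binary search over the powers of $\gamma$ therefore finds a value $v$ that yields a flow, while $\gamma v$ yields prices. The volume of these prices is at most $\gamma^{31}$ times the value of the flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:demands}]
We remove arc capacities in the standard way. Replace an arc $(v,v')$ of capacity $c$ by a new node $z$ with $b_z=-c$ and two arcs $(v,z)$ and $(v',z)$, and add $c$ to $b_{v'}$. The arc $(v,z)$ inherits the constraints of $(v,v')$.

Give each arc that lies in no constraint the constraint $f_e\le\|b\|_1+1$. This does not affect feasibility, because cancelling cycles preserves all constraints and leaves every entry at most $\|b\|_1$.

Use the exact algorithm of~\cite{CKLPPS22} to find an integral flow with demand $b$ and entries at most $\|b\|_1$, ignoring the polymatroidal constraints. If there is none, report infeasibility. Otherwise apply Proposition~\ref{prop:core}. Its first case gives the required flow. Its second case proves infeasibility, since a flow $f'$ of congestion $1$ would have $\ip{\len_y}{f'}\le\vol(y)$.
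\end{proof}

\subsection{Rounding Prices to Cuts}

Call an instance \emph{local} if the sets $E_i$ partition the arcs, all coefficients are $1$, and the arcs of each $E_i$ share a head or share a tail. For a node set $X$, let $\partial X$ be the set of arcs leaving $X$.

\begin{lemma}\label{lem:cut}
In a local instance, let $y$ be prices under which every $s$-$t$ path has length at least $1$. Using $O(N\log N)$ time and $O(N)$ evaluations, we can find $X$ with $s\in X$, $t\notin X$ and
\[
\sum_iF_i(E_i\cap\partial X)\le\vol(y).
\]
\end{lemma}
\begin{proof}
Let $d(v)$ be the smaller of $1$ and the distance from $s$ to $v$. For $\theta\in[0,1)$, let $X_\theta=\{v:d(v)\le\theta\}$.

Suppose the arcs of $E_i$ have the common head $v$. They can leave $X_\theta$ only if $\theta<d(v)$, and each one that does has $y_e\ge d(v)-\theta$. Suppose instead that they have the common tail $v$. They can leave $X_\theta$ only if $\theta\ge d(v)$, and each one that does has $y_e\ge\theta-d(v)$. In both cases, monotonicity of $F_i$ gives
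\[
\int_0^1F_i(E_i\cap\partial X_\theta)\,d\theta\le\int_0^\infty F_i(\{e\in E_i:y_e\ge r\})\,dr=\bar F_i(y_i).
\]
So some $\theta$ meets the bound. As $\theta$ grows, $E_i\cap\partial X_\theta$ changes at most $|E_i|+1$ times. One sweep therefore finds the best $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cases}]
(1) A polymatroidal network has one constraint on the arcs entering each node and one on the arcs leaving it. A cut assigns each crossing arc to its tail or its head, and pays the polymatroid values of the assigned sets~\cite{LM82}. Subdivide each arc once, giving its first half to the tail's constraint and its second half to the head's. The instance is now local, so Theorem~\ref{thm:maxflow} and Lemma~\ref{lem:cut} apply. Assign each crossing arc according to which of its halves is cut.

(2) Let commodity $j$ have terminals $s_j,t_j$ and demand $d_j$. Take $k$ copies of the network, and identify $t_j$ in copy $j$ with $s_{j+1}$ in copy $j+1$. Give the arcs of copy $j$ the coefficient $d_j$. Extend each $F_i$ to the copies of $E_i$ by
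\[
F_i'(X)=F_i(\{e:\text{some copy of $e$ lies in }X\}).
\]
A non-negative vector lies in $\cP(F_i')$ exactly when its sum over the copies lies in $\cP(F_i)$. So feasible $s_1$-$t_k$ flows of value $v$ correspond to concurrent flows of throughput $v$.

(3) Discard elements of non-positive weight. Use one arc from $s$ to $t$ for each remaining element $e$, with coefficient $1/w_e$ in each of the $k$ constraints. A flow $f$ represents the point $x_e=f_e/w_e$, whose weight is the value of $f$.
\end{proof}

\section{An $O(\log n)$-Approximation for All Polymatroidal Cut Functions}\label{sec:partition}

We now prove Theorem~\ref{thm:partition}. A \emph{feasible hypergraph flow} assigns to each hyperedge $h$ a vector in $\R^h$ with sum zero, whose positive part lies in $w_h\cP(F_h^-)$ and whose negative part lies in $w_h\cP(F_h^+)$. Its demand at a vertex is the sum of the entries at that vertex. For disjoint sets $A,B$ with $0<\mu(A)\le\mu(B)$, put
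\[
\chi=\mu\circ\Big(\ones_A-\frac{\mu(A)}{\mu(B)}\ones_B\Big).
\]
The flow decomposition theorem and the cut-matching game of~\cite{COT23} together give the following reduction.

\begin{theorem}[\cite{COT23}]\label{thm:game}
Suppose an oracle, given $A$ and $B$ as above, returns a number $\phi>0$ together with:
\begin{enumerate}
\item a set $S$ with $\chi(S)>0$ and $\delta_G(S)\le3\phi\,\chi(S)$;
\item a feasible hypergraph flow that sends at least $\phi\mu(A)/2$ units from $A$ to $B$, and whose demand at each vertex $v$ lies between $0$ and $\phi\chi_v$.
\end{enumerate}
Then $O(\log^3n)$ oracle calls and $\tilde O(\spars(G))$ further time give an $O(\log n)$-approximate minimum ratio-cut with constant probability.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
We implement the oracle. For a trial value $\phi$, build a digraph whose nodes are the vertices of $G$, its hyperedges, and two terminals $s,t$.
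\begin{itemize}
\item For each $v\in h$, include the arcs $(v,h)$ and $(h,v)$. Constrain the arcs entering $h$ by $w_hF_h^-$ and those leaving $h$ by $w_hF_h^+$.
\item For $v\in A$, include $(s,v)$ with capacity $\phi\chi_v$. For $v\in B$, include $(v,t)$ with capacity $-\phi\chi_v$.
\end{itemize}
Omit arcs whose singleton value is zero. By submodularity, they do not affect the value of any set. The instance is local and has size $O(\spars(G))$.

Theorem~\ref{thm:maxflow} with $\eps=1$ and Lemma~\ref{lem:cut} give a feasible flow $f$ of value $v^\circ$ and a cut $X$ of cost at most $2v^\circ$. If $t$ is unreachable, take $f=0$ and let $X$ be the set of nodes reachable from $s$.

Suppose $v^\circ\ge\phi\mu(A)/2$. Give hyperedge $h$ the entries $f_{(v,h)}-f_{(h,v)}$ for $v\in h$. These sum to zero. Their positive and negative parts are dominated by the flow entering and leaving $h$, respectively. So they form a hypergraph flow as in item~2 of Theorem~\ref{thm:game}.

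Otherwise let $S$ be the set of vertices of $G$ in $X$. The cut pays at least $w_hF_h^+(h\setminus S)$ if $h\in X$, and at least $w_hF_h^-(h\cap S)$ if $h\notin X$. On the arcs at $s$ and $t$ it pays $\phi\mu(A)-\phi\chi(S)$. Therefore
\[
\delta_G(S)+\phi\mu(A)-\phi\chi(S)\le2v^\circ<\phi\mu(A),
\]
which gives $\delta_G(S)<\phi\chi(S)$.

Try all powers of two in a sufficiently wide polynomial range. The largest yields a set, because the flow that can leave $A$ is polynomially bounded. If the smallest also yields a set $S$, then $\delta_G(S)$ is below every non-zero value of $\delta_G$. In that case $\delta_G(S)=0$ and $\chi(S)>0$, so both sides have positive weight and $S$ is an optimal ratio-cut. Otherwise some $\phi$ yields a flow while $2\phi$ yields a set, and this pair answers the oracle call.

Each call uses $\spars(G)^{1+o(1)}$ time and evaluations, so Theorem~\ref{thm:game} completes the proof.
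\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:omitted}

\subsection{An Almost-Linear Time Algorithm via Sampled Capacity}

\begin{proof}[Proof of Lemma~\ref{lem:concentration}]
Let $U^0=W^{-3}$, and let $\bar U=\sum\omega u$ be the sum over the supply steps so far. By convexity, $\bar U\in\tau\cP(F)$.

Fix an arc $e$ and a value $Y=U^0(1+\eta)^j\ge2U^0$, and follow the run until $U_e$ reaches $Y$ or the run ends. In each supply step the increment $X$ of $U_e$ lies in $[0,\eta Y]$ and has conditional mean $\omega u_e$. By convexity of the exponential,
\[
\Ex\exp\Big(\frac{\eps X}{\eta Y}\Big)\le1+\frac{(\gamma-1)\,\omega u_e}{\eta Y}\le\exp\Big(\frac{(\gamma-1)\,\omega u_e}{\eta Y}\Big).
\]
Hence
\[
\exp\Big(\frac{\eps(U_e-U^0)-(\gamma-1)\bar U_e}{\eta Y}\Big)
\]
is a non-negative supermartingale with initial value $1$.

Suppose $U_e$ reaches $Y$ while $\bar U_e\le\gamma^{-2}(Y-U^0)$. Using $\gamma-1\le\eps\gamma$ and $Y-U^0\ge Y/2$, the exponent is then at least
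\[
\frac{\eps(1-\gamma^{-1})}{2\eta}\ge\frac{\eps^2}{4\eta}\ge\frac{CL}4 .
\]
By optional stopping and Markov's inequality, this has probability at most $W^{-C/4}$.

By Lemma~\ref{lem:invariants}, there are $O(mL/\eta)=O(CW^5)$ pairs $(e,Y)$ to consider. Outside the union of these events, the run ends with $U_e\le2U^0+\gamma^2\bar U_e$ for every $e$. Finally, $U^0\ones\in\eps\cP(F)$, because every non-empty set of arcs has at most $m$ elements and value at least $1/W$.
\end{proof}

\subsection{From Feasibility to Maximum Flows and Minimum Cuts}

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Let $f$ be the given flow. Its residual graph contains every arc of $D$, and the reverse of every arc with $f_e>0$. Delete the arcs whose endpoints lie in different strongly connected components of this graph. They have $f_e=0$. Any other flow with demand $b$ differs from $f$ by a non-negative combination of residual cycles, so it also vanishes on them.

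In each component, fix a root, an out-tree and an in-tree. For each remaining arc $e$, form the closed residual walk that follows the out-tree to the tail of $e$, crosses $e$, and returns along the in-tree. This walk uses each residual arc at most three times. Let $f^0$ be $f$ plus $1/(6m)$ times the sum of these walks. This sum can be computed in linear time by subtree sums.

No entry changes by more than $1/2$. An arc with $f_e\ge1$ thus keeps at least $1/2$. An arc with $f_e=0$ has no reverse copy and lies on its own walk, so it receives at least $1/(6m)$.
\end{proof}

\end{document}
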